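\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{THEOR}{Theorem}[section]
\newtheorem{PROP}[THEOR]{Proposition}
\newtheorem{LEM}[THEOR]{Lemma}
\newtheorem{COR}[THEOR]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathsf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Totally geodesic families of Prym varieties]{Totally geodesic families of Prym varieties of curves of small gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Coleman--Oort conjecture for Prym varieties of curves whose gonality is at most a fixed small power of the dimension of the Prym. There is an absolute constant $c$ such that, if Pryms of (possibly ramified) double covers of curves of gonality at most $k$ are dense in a totally geodesic subvariety of $\A_p^\delta$, then its members share a constant isogeny factor of dimension at least $p-k^c$. Hence for $p>k^c$ only finitely many of these Pryms are simple with complex multiplication. Both statements come from a local theorem on the factors of the Jacobian of an arbitrary cover of $\PP^1$. The monodromy group need not be abelian, and the branch points may move in any way.
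\end{abstract}

\maketitle

\section{Introduction}

This paper concerns covers of $\PP^1$ and the version of the Coleman--Oort conjecture in which Jacobians are replaced by Prym varieties.

Shimura subvarieties of $\A_g$ are totally geodesic for the Siegel metric \cite{moonen}. The Coleman--Oort conjecture says that for large $g$ the Torelli locus generically contains none of positive dimension. The hyperelliptic and superelliptic cases are treated in \cite{lz}, \cite{clz}. A recent preprint of Chen \cite{chen} gives a proof for all $g\geq 1000$.

The corresponding question for the Prym loci in $\A_p^\delta$, the moduli space of $p$-dimensional abelian varieties with a polarisation of type $\delta$, was raised in \cite{cfgp}, \cite{fg}, \cite{fgm}. These papers also construct many examples in low dimension. Chen's theorem does not apply here, because only one factor of the Jacobian is assumed to move geodesically. Upper bounds for the dimension of totally geodesic submanifolds of the Prym locus are given in \cite{cf}.

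The closest result to ours is due to Frediani \cite{fr}. She considers the family of all covers of $\PP^1$ of a given topological type with group $(\Z/N\Z)^m$, $N$ even. Assuming that a multiplication map is surjective, she shows that the associated family of Pryms is not totally geodesic once the genus is large in terms of $N$. This leaves open whether such a family \emph{contains} Shimura subvarieties, which is what matters for CM points.

We treat all subvarieties and all monodromy groups. In the statements, $c$ denotes a sufficiently large absolute constant.

\begin{THEOR}\label{A}
Let $k\geq2$, and let $Z\subset\A_p^\delta$ be an irreducible totally geodesic subvariety. Assume that Prym varieties of double covers, \'etale or ramified, of smooth curves of gonality at most $k$ are Zariski dense in $Z$. Then there is an abelian variety $A_0$ with $\dim A_0\geq p-k^c$ which is an isogeny factor of every member of $Z$.
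\end{THEOR}

The factor $A_0$ really occurs (Example 1). Combining Theorem \ref{A} with the Andr\'e--Oort theorem we obtain a finiteness statement in the style of Coleman.

\begin{COR}\label{B}
Let $k\geq 2$ and $p>k^c$. Only finitely many points of $\A_p^\delta$ are simple Prym varieties of CM type attached to double covers of curves of gonality at most $k$.
\end{COR}

Theorem \ref{A} is a case of a result on arbitrary covers. Let $D\to\PP^1$ be a connected cover of degree $d\geq2$, with Galois closure $C$ and monodromy group $G\subset S_d$. A subrepresentation $W\subset\Q^d$ gives a polarised Hodge structure
\[
H(W)=(H^1(C,\Q)\otimes W)^G\subset H^1(D,\Q),
\]
that is, an isogeny factor of $JD$. Jacobians, Pryms of intermediate covers and the Prym--Tyurin varieties of \cite{adfio} all arise in this way. We call a branch point \emph{essential} for $W$ if its local monodromy acts non-trivially on $W$.

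\begin{THEOR}\label{C}
Consider a holomorphic family of degree $d$ covers of $\PP^1$ of constant topological type, parametrised by a ball. Assume that the image of the period map of $H(W)$ lies in a totally geodesic complex submanifold of the Siegel space and contains a non-empty open subset of it. Then for every irreducible $V_\Q\subset W$, either $H(V_\Q)$ is constant, or at most $d^c$ branch points are essential for $V_\Q$.
\end{THEOR}

In particular, the boundedness theorem of \cite{fr} holds for every finite group, with no hypothesis on the multiplication map.

\begin{COR}\label{D}
Let $G$ be a finite group and $\iota\in G$ an involution. Consider the family of all $G$-covers $\tilde C\to\PP^1$ of a given topological type. If there are more than $|G|^c$ branch points, the Pryms of $\tilde C\to\tilde C/\langle\iota\rangle$ give a subvariety which is not totally geodesic.
\end{COR}

We do not settle the Prym question in full: curves of gonality larger than $p^{1/c}$ are not covered. Nor do we lower Chen's bound for Jacobians. The exponent $c$ is effective, but we have not optimised it.

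Let us describe the technique. In \cite{fr} the second fundamental form is evaluated on a well chosen tangent vector. For an arbitrary subvariety we cannot choose the tangent vector. Instead we restrict to a geodesic disc, along which the holomorphic forms split into a flat part $U$ and a moving part of rank $r$. There are three steps.
\begin{enumerate}
\item A Cauchy--Schwarz argument bounds $r$ when $U$ is small.
\item When $U$ is large, the flat forms solve a first order system of partial differential equations, and the branch points must follow its characteristics. A third order consequence of the geodesic condition then bounds $r$ again.
\item When $r$ is small and there are many essential branch points, the same system forces $r=0$.
\end{enumerate}
The first step adapts the fact that a hyponormal operator which is complex symmetric, in the sense of \cite{gp}, is normal. The second uses multiplication by the branch values and by their velocities, as in Dubrovin's Frobenius structures on Hurwitz spaces \cite{dub}. Studying flat forms through their liftings to the total space is a standard device; see \cite{gst}.

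In Section 2 we describe the variation of $H(V_\Q)$ in terms of the motion of the branch points. Section 3 contains the three steps above. In Section 4 we deduce the results just stated and give examples.

\section{Covers of $\PP^1$}

Let $x:C\to\PP^1$ be the Galois closure of a connected cover of degree $d$, with group $G\subset S_d$. We choose the coordinate so that $\infty$ is not a branch point. Fix a non-trivial irreducible subrepresentation $V_\Q\subset\Q^d$. Put $V=V_\Q\otimes\C$ and $q=\dim V\leq d$, and let $n$ be the number of essential branch points.

The irreducible constituents of $V$ are Galois conjugate, so they have the same kernel. Hence:
\begin{equation}\label{ess}
\text{an essential local monodromy is non-trivial on every non-zero subrepresentation of }V.
\end{equation}

Unless we say otherwise, a \emph{function} or a \emph{form} is a meromorphic function or $1$-form on $C$ which takes values in $V$ and is $G$-equivariant. Products are taken with the standard bilinear form of $\C^d$. Since $V^G=0$, a function without poles is zero.

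We call a number \emph{bounded} if it is at most a power of $d$ with absolute exponent. We say that $n$ is \emph{large} if it exceeds a suitable bounded number.

\begin{LEM}\label{count}
\begin{enumerate}
\item Let $S$ be a finite $G$-stable set of non-zero scalar meromorphic functions on $C$, with poles only over $\infty$ and of order at most $j$. Then their zeros lie over at most $j|S|$ points of $\C$.
\item If $n>jd^2$, a function whose poles lie over $\infty$ and have order at most $j$ is zero.
\end{enumerate}
\end{LEM}

\begin{proof}
The product of the elements of $S$ is a non-zero polynomial in $x$ of degree at most $j|S|$. This gives (1).

For (2), let $f=(f_1,\dots,f_d)\neq0$. The group $G$ permutes the $f_a$, hence also the non-zero differences $f_a-f_b$. Let $\gamma$ generate the stabiliser of a point over an essential branch point. The values of $f$ span a subrepresentation, so $f\circ\gamma\neq f$ by \eqref{ess}. Thus some non-zero difference $f_a\circ\gamma-f_a$ vanishes at that point. Now (1) gives $n\leq jd^2$.
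\end{proof}

Let $\cE$ be the rank $q$ vector bundle on $\PP^1$ whose local sections are the holomorphic forms. Then $E=H^0(\cE)$ is the $(1,0)$-part of $H(V_\Q)$. By Serre duality, $H^1(\cE(-j))$ is dual to the space of functions in Lemma \ref{count}(2). So $H^1(\cE)=0$, and
\begin{equation}\label{split}
\cE\cong\bigoplus_{a=1}^q\cO(m_a),\qquad m_a\geq j-1\quad\text{if }n>jd^2.
\end{equation}

We write a form as $\omega=\phi_\omega\,dx$. At a ramification point over the branch point $e$, we use a coordinate $w$ with $x=e+w^m$. There $\omega$ is holomorphic exactly when $\phi_\omega$ has a pole of order at most $m-1$. Over $\infty$ it is holomorphic exactly when $\phi_\omega=O(x^{-2})$.

Let $\cP$ be the space of equivariant systems of principal parts of order at most $m-1$ at the ramification points. We have $\cP=\bigoplus_e\cP_e$, where only the essential $e$ contribute and $\dim\cP_e\leq q$. The space $\cP$ carries the non-degenerate symmetric form
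\[
(a,b)=\sum\Res(a\cdot b\,dx),
\]
and $x$ acts on $\cP_e$ as the scalar $e$.

For $\omega\in E$, let $\hat\omega\in\cP$ be the principal part of $\phi_\omega$. This embeds $E$ in $\cP$, so
\begin{equation}\label{dim}
\dim E\leq nq .
\end{equation}
The image is isotropic, by the residue theorem. By Mittag-Leffler, $a\in\cP$ is the principal part of a function with no other poles if and only if $(a,\hat\omega)=0$ for all $\omega\in E$.

Now let the cover vary over a disc $\Delta$ with coordinate $t$, keeping its topological type. A dot denotes the $t$-derivative at constant $x$, and $\partial_t$ denotes the $t$-derivative at constant $w$. If $\omega=dz$ is a family of holomorphic forms near a ramification point, then
\begin{equation}\label{dot}
\dot\omega=d\dot z,\qquad \dot z=\partial_tz-\dot e\,\partial_xz=\partial_tz-\dot e\,\phi_\omega .
\end{equation}
Periods can be computed on cycles whose projection to $\PP^1$ is fixed. Hence, for a holomorphic family $\omega(t)\in E_t$, the forms of the second kind $\dot\omega$ and $\ddot\omega$ represent the first two Gauss--Manin derivatives of $\omega$.

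Let $\Lambda$ be the operator on $\cP$ which acts on $\cP_e$ as $\dot e$. Up to a constant, the cup product of two forms of the second kind is $\sum\Res\big((\int\alpha)\cdot\beta\big)$. Applying this to $\omega$ and $\dot\eta$, we see that the differential of the period map is the symmetric form
\begin{equation}\label{KS}
P(\omega,\eta)=(\Lambda\hat\omega,\hat\eta),\qquad\omega,\eta\in E .
\end{equation}
We put $U=\ker P$ and $r=\operatorname{rank}P$. Thus $u\in U$ if and only if $\Lambda\hat u$ is the principal part of a function with no other poles. This function is unique, and we call it $f_u$.

\section{Covers moving along a geodesic disc}

Let $h(\alpha,\beta)=i\int_C\alpha\wedge\bar\beta$ be the Hodge product. We say that the family over $\Delta$ is \emph{geodesic} if there is a non-zero self-adjoint antilinear map $\sigma:E_0\to E_0$ with $\sigma^3=\sigma$ such that, in cohomology,
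\begin{equation}\label{geo}
E_t=\{\,\omega(t)=\omega+t\,\overline{\sigma\omega}\ :\ \omega\in E_0\,\}.
\end{equation}
This is the usual linear description of a totally geodesic disc in the bounded realisation of the Siegel space. Such a disc is homogeneous. After a M\"obius change of $t$, we may therefore take any point of $\Delta$ as the origin, and we may shrink $\Delta$.

By \eqref{geo}, $P_t(\omega(t),\eta(t))$ does not depend on $t$. It equals $h(\omega,\sigma\eta)$ up to a non-zero constant. So $U_t$ is the flat subspace $\ker\sigma$. On $T=U_0^\perp$, which has dimension $r$, the map $\sigma$ is an antiunitary involution.

\begin{THEOR}\label{local}
For a geodesic family, $n$ is bounded.
\end{THEOR}

For the rest of this section the family is geodesic and $n$ is large. We will show that $r=0$, contradicting $\sigma\neq0$.

\subsection{A positivity argument}

\begin{PROP}\label{pos}
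We have $r\leq2\dim U+4q$.
\end{PROP}

\begin{proof}
The vectors $v\in T$ with $\sigma v=v$ form a real space of dimension $r$. We impose three conditions in turn:
\begin{itemize}
\item $v$ vanishes over $\infty$, so that $xv\in E$;
\item $xv\in T$;
\item $\eta:=\sigma(xv)$ vanishes over $\infty$, so that $x\eta\in E$.
\end{itemize}
Together these are at most $2q+2\dim U+2q$ real linear conditions. Suppose that they have a solution $v\neq0$. By \eqref{KS} we have $P(xv,\eta)=P(x\eta,v)$. Therefore
\[
\|xv\|^2=h(xv,\sigma\eta)=h(x\eta,v)=h(\eta,\bar xv)\leq\|\eta\|\,\|\bar xv\|=\|xv\|^2 .
\]
Equality forces $\eta=\bar xv$. This is absurd, since $\eta$ and $v$ are holomorphic.
\end{proof}

\subsection{The flat part}

Let $\cN$ be the sheaf on $\PP^1$ of pairs $(\omega,f)$, where $\omega$ is a holomorphic form and $f$ is a function. We require $f-\dot e\phi_\omega$ to be regular at the ramification points, and $f$ to be regular elsewhere. This is a vector bundle of rank $2q$ which varies holomorphically with $t$. The map $u\mapsto\tilde u=(u,f_u)$ identifies $U$ with $H^0(\cN)$.

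After moving the origin and shrinking $\Delta$, the splitting type $\cN\cong\bigoplus\cO(n_j)$ is constant. For each $j$ with $n_j\geq0$, choose a section $\tilde u_j=(\phi_j\,dx,f_j)$ of the $j$-th summand which vanishes to order $n_j$ at $\infty$ and is holomorphic in $t$. The $x^i\tilde u_j$ with $0\leq i\leq n_j$ form a basis of $H^0(\cN)$.

Call a non-empty set $J$ of indices \emph{closed} if, for every $j\in J$, we have $n_j\geq1$ and $J$ contains all $l$ with $n_l\geq\max(0,n_j-2)$.

\begin{PROP}\label{pde}
Let $J$ be closed, and consider the rows $\phi=(\phi_j)_{j\in J}$ and $f=(f_j)_{j\in J}$. There are square matrices $a$, $b$, polynomial in $x$ and holomorphic in $t$, such that
\begin{equation}\label{system}
f=\phi\,b,\qquad\dot\phi+\partial_x(\phi\,b)=\phi\,a .
\end{equation}
In $\chi(x,\lambda)=\det(\lambda-b(x))$, the coefficient of $\lambda^{|J|-i}$ has degree at most $2i$. Moreover $\chi(e,\dot e)=0$ for every essential branch point $e$.
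\end{PROP}

\begin{proof}
If $u(t)\in U_t$, the form $\nabla u:=\dot u+df_u$ is holomorphic by \eqref{dot}. It lies in $U_t$, because $U$ is flat. Fix $j\in J$, and for $0\leq i\leq n_j$ put
\[
v_i=\nabla(x^iu_j)=x^iv_0+i\,x^{i-1}f_j\,dx\in U .
\]
Then $v_{i+2}-2xv_{i+1}+x^2v_i=0$. The same combination of the $f_{v_i}$ has poles only over $\infty$, of order at most $2$. So it vanishes by Lemma \ref{count}. It follows that
\[
\tilde v_i=x^i\tilde v_0+i\,x^{i-1}y,\qquad y:=\tilde v_1-x\tilde v_0 .
\]
The first component of $y$ is $f_j\,dx$.

Write $\tilde v_0=\sum_la_{lj}\tilde u_l$ and $y=\sum_lb_{lj}\tilde u_l$, with polynomial coefficients and $n_l\geq0$. As $\tilde v_i$ is a global section, $x^ia_{lj}+ix^{i-1}b_{lj}$ has degree at most $n_l$. Using this for $i=n_j$ and $i=n_j-1$, we get
\[
\deg b_{lj}\leq n_l-n_j+2,\qquad\deg a_{lj}\leq n_l-n_j+1 .
\]
So only indices $l\in J$ occur. Taking first components gives \eqref{system}. The degree bound for $\chi$ follows by expanding the principal minors of $b$.

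Finally, expand $\phi$ in powers of $w$ at a point over an essential $e$. By \eqref{ess}, some exponent is not divisible by $m$. Let $\nu$ be the least such exponent, and let $\theta(t)\not\equiv0$ be its coefficient. The matrices $a$ and $b$ involve only powers of $w^m$. The coefficient of $w^{\nu-m}$ in the second equation of \eqref{system} therefore gives $\theta\,(b(e)-\dot e)=0$. Hence $\chi(e,\dot e)=0$ for all $t$.
\end{proof}

\subsection{A third order identity}

In this subsection we work at $t=0$. For linear maps defined on $E$, we write $F\approx F'$ if $F-F'$ has bounded rank. We regard bilinear forms on $E$ as maps $E\to E^*$, and we put
\[
\mu_j(\omega,\eta)=(\Lambda^j\hat\omega,\hat\eta).
\]
These forms are symmetric, with $\mu_0=0$ and $\mu_1=P$. Choose $X\in\End E$ which is multiplication by $x$ on the forms vanishing over $\infty$.

\begin{PROP}\label{moments}
There is $M\in\End E$ with $PM\approx M^{\mathsf T}P$ such that, for all $j\geq1$, the rank of $\mu_j-jPM^{j-1}$ is at most $j^2$ times a bounded number.
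\end{PROP}

\begin{proof}
Let $E^1\subset E$ consist of those $\omega$ for which $\omega(t)$ vanishes over $\infty$ modulo $t^3$. Its codimension is at most $3q$. For $\omega\in E^1$, the form $x\omega(t)$ has at most simple poles over $\infty$, with residues $O(t^3)$. Since $H^1(\cE)=0$, we can remove these poles by a correction which is $O(t^3)$. Thus
\begin{equation}\label{expand}
x\,\omega(t)\equiv(X\omega)(t)+t\,(M\omega)(t)+t^2(N\omega)(t)\pmod{t^3}
\end{equation}
for linear maps $M,N:E^1\to E$. We extend them arbitrarily to $E$.

By \eqref{KS}, multiplication by $x$ is symmetric for $P_t$. The form $P_t$ is constant in the frame $\omega(t)$. Hence $PX$, $PM$ and $PN$ are symmetric on $E^1$, so they are symmetric on $E$ up to bounded rank.

Write $\omega'$ and $\omega''$ for the values of $\dot\omega(t)$ and $\ddot\omega(t)$ at $t=0$. By \eqref{geo}, the class of $\omega'$ has type $(0,1)$, and $\omega''=d\psi_\omega$ for a unique function $\psi_\omega$. Differentiating \eqref{expand} gives
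\begin{equation}\label{comm}
x\omega'\approx(X\omega)'+M\omega,\qquad
x\omega''\approx(X\omega)''+2(M\omega)'+2N\omega .
\end{equation}
So the function $g_\omega=x\psi_\omega-\psi_{X\omega}$ satisfies
\begin{equation}\label{dg}
dg_\omega\approx\psi_\omega\,dx+2(M\omega)'+2N\omega .
\end{equation}

At a ramification point, $\psi_\omega$ differs by a constant from
\[
\ddot z=\partial_t^2z-2\dot e\,\partial_x\partial_tz-\ddot e\,\partial_xz+\dot e^2\partial_x^2z .
\]
Hence $\psi_\omega\,dx-\dot e^2d\phi_\omega$ is holomorphic there. By \eqref{dot} and \eqref{dg}, for $\omega\in E^1$ the principal part of $g_\omega$ at the ramification points is $\Lambda^2\hat\omega-2\Lambda\widehat{M\omega}$.

Over $\infty$ we have $g_\omega=O(x)$. After $3q$ further linear conditions on $\omega$, the form $g_\omega\,dx$ is therefore holomorphic. We obtain $R\in\End E$ with
\begin{equation}\label{quad}
R\omega\approx g_\omega\,dx,\qquad
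\Lambda^2\hat\omega\approx2\Lambda\widehat{M\omega}+\widehat{R\omega}.
\end{equation}

To compute $R$, multiply \eqref{dg} by $x$ and subtract \eqref{dg} for $X\omega$. Applying the first relation of \eqref{comm} to $M\omega$, we find
\[
d(xg_\omega-g_{X\omega})\approx2R\omega+2M^2\omega+2[X,N]\omega+2\big([X,M]\omega\big)' .
\]
The left hand side is exact, and the class of the last term has type $(0,1)$. Hence
\begin{equation}\label{R}
R\approx-M^2-[X,N].
\end{equation}

Now \eqref{quad} gives $\mu_{j+2}\approx2\mu_{j+1}M+\mu_jR$, uniformly in $j$. In particular
\[
\mu_2\approx2PM,\qquad\mu_3\approx3PM^2-P[X,N].
\]
Up to bounded rank, $\mu_3$ and $PM^2$ are symmetric, while $P[X,N]$ is skew. So $P[X,N]\approx0$, and $P(M^2+R)\approx0$ by \eqref{R}.

Put $\epsilon_j=\mu_j-jPM^{j-1}$, so that $\epsilon_0=\epsilon_1=0$. Then
\[
\beta_j:=\epsilon_{j+2}-2\epsilon_{j+1}M-\epsilon_jR\approx jPM^{j-1}(M^2+R).
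\]
Move the factors $M$ past $P$ one at a time. This shows that the rank of $\beta_j$ is at most $j+1$ times a bounded number. By induction, the image of $\epsilon_j$ lies in the sum of the images of $\beta_0,\dots,\beta_{j-2}$. The proposition follows.
\end{proof}

\begin{COR}\label{rank}
The rank $r$ is bounded.
\end{COR}

\begin{proof}
If $\dim U\leq8q^2$, this follows from Proposition \ref{pos}. Otherwise $\max n_j\geq4q$. List the $n_j$ in decreasing order, and stop just before the first drop larger than $2$. There are at most $2q$ of them, so the indices listed form a closed set.

Take the polynomial of Proposition \ref{pde} at $t=0$, and remove its repeated factors. We get a squarefree polynomial $\chi(x,\lambda)$ of bounded degree, monic in $\lambda$, with $\chi(x,\Lambda)=0$ on $\cP$.

For $F=\sum_jF_j(x)\lambda^j$, put $[F]=\sum_jPM^jF_j(X)$. If $F$ has bounded degree, Proposition \ref{moments} gives
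\[
(F(x,\Lambda)\hat\omega,\hat\eta)\approx[\partial_\lambda F](\omega,\eta).
\]
Taking $F=\chi$ and $F=\lambda\chi$, we get $[\partial_\lambda\chi]\approx0$ and $[\chi]+[\lambda\partial_\lambda\chi]\approx0$. For bounded $i$ and $l$ we also have
\[
[\lambda^ix^lF]\approx(M^{\mathsf T})^i[F]X^l .
\]
Hence $[\chi]\approx0$ as well.

The discriminant $\delta(x)\neq0$ of $\chi$ is a combination of $\chi$ and $\partial_\lambda\chi$ with polynomial coefficients of bounded degree. Therefore $P\,\delta(X)=[\delta]\approx0$. On the forms vanishing to order $\deg\delta$ over $\infty$, the operator $\delta(X)$ is multiplication by $\delta(x)$, so it is injective there. Thus $\delta(X)$ has bounded corank, and $P\approx0$.
\end{proof}

\subsection{Deformations of bounded rank}

\begin{LEM}\label{scalar}
The set $J=\{j:n_j\geq0\}$ is closed and has $q$ elements, and the matrix $\phi$ is generically invertible. Moreover there is a decomposition $V=\bigoplus V_\alpha$, independent of $t$, such that $\Phi=\phi\,b\,\phi^{-1}$ acts on each $V_\alpha$ as a scalar meromorphic function $\lambda_\alpha$.
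\end{LEM}

\begin{proof}
Fix $t$. Let $\omega_a$ be a section of the summand $\cO(m_a)$ in \eqref{split} which vanishes to order $m_a$ at $\infty$. Put $\ell=rq^2$, a bounded number. Since $n$ is large, all $m_a>\ell$.

The matrix $\big(P(x^i\omega_a,x^j\omega_{a'})\big)_{i,j}$ is a Hankel matrix of rank at most $r$, and both its sizes exceed $r$. For a functional on binary forms, the rank of a catalecticant matrix is the minimum of its two sizes and of the least degree of a non-zero apolar form (Sylvester; see \cite[\S1.3]{ik}). So each of these $q^2$ matrices has a non-zero apolar form of degree $r$. Their product is a polynomial $Q(x)\neq0$ of degree at most $\ell$ with
\[
x^iQ\omega_a\in U\qquad\text{for }0\leq i\leq m_a-\ell .
\]
By Lemma \ref{count} and induction on $i$, we have $f_{x^iQ\omega_a}=x^if_{Q\omega_a}$ in this range.

Define an equivariant $\End V$-valued function $\Psi$ by $\Psi\phi_{\omega_a}=f_{Q\omega_a}$. The functions $x^{m_a+2}\phi_{\omega_a}$ form a frame over $\infty$. So $\Psi$ has poles of order at most $\ell+2$ there. It is regular at the finite unramified points.

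Let $y$ be a ramification point over $e$, with stabiliser $\langle\gamma\rangle$. Then $(\Psi-\dot eQ)\phi_\omega$ is regular at $y$ for every local section $\omega$ of $\cE$. We apply this to the forms $w^jv\,dx$, where $-m<j\leq0$ and $v$ lies in the corresponding eigenspace of $\gamma$. It follows that $\Psi$ is regular at $y$, and that
\begin{equation}\label{value}
\Psi(y)=\dot e\,Q(e)\quad\text{on }(1-\gamma)V .
\end{equation}

For $u\in U$, the function $Qf_u-\Psi\phi_u$ has poles only over $\infty$, of order at most $\ell$. So it vanishes, and $f_u=Q^{-1}\Psi\phi_u$. The $\tilde u_j$ are independent over $\C(x)$, hence so are the $u_j$. Their span contains every $Q\omega_a$, so there are exactly $q$ of them.

The sections $\widetilde{Q\omega_a}$ give a generically bijective map $\bigoplus\cO(m_a-\ell)\to\bigoplus_{j\in J}\cO(n_j)$. Hence $n_j\geq1$ for all $j\in J$, and $J$ is closed. By \eqref{system}, $\Phi=Q^{-1}\Psi$.

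Let $K$ be the normal subgroup of those $g\in G$ with $\Psi\circ g=\Psi$. Equivalently, $g$ commutes with all values of $\Psi$. Extend $\Psi$ by zero on $V^\perp\subset\C^d$. Then $G$ permutes its $d^2$ entries. Apply Lemma \ref{count}(1) to their non-zero differences. It shows that the local monodromies lie in $K$, except over at most $(\ell+2)d^4$ branch points.

Let $V=\bigoplus V_\alpha$ be the $K$-isotypical decomposition. Let $\Psi_\alpha$ be the trace-free part of $\Psi|_{V_\alpha}$, extended by zero. Suppose that $\Psi_\alpha\neq0$, and let $e$ be an essential branch point with monodromy in $K$. By \eqref{ess} there is a point $y$ over $e$ with $(1-\gamma)V_\alpha\neq0$. This subspace generates the isotypical $K$-module $V_\alpha$, and $\Psi(y)$ commutes with $K$. So \eqref{value} gives $\Psi_\alpha(y)=0$.

The group $G$ permutes the entries of all the $\Psi_\alpha$. By Lemma \ref{count}(1), there are at most $(\ell+2)d^3$ such $e$. This is impossible for large $n$. So $\Phi$ is scalar on each $V_\alpha$.

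The group $K$ may depend on $t$. However, one subgroup occurs for uncountably many $t$. By analyticity its decomposition works for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Each $\lambda_\alpha$ is a root of $\det(\lambda-b)$. So it is holomorphic on the total space away from $x=\infty$, and it is $O(x^2)$ there. For $\omega\in E$, the function $\Phi\phi_\omega$ therefore has poles only at the ramification points.

We claim that $(\Phi-\dot e)\phi_\omega$ is regular at each of these. Granting this, $\Lambda\hat\omega$ is the principal part of $\Phi\phi_\omega$. Then $\omega\in U$, so $r=0$, which is the desired contradiction.

Fix a ramification point and an index $\alpha$. Write $(\lambda_\alpha-\dot e)\partial_x=v\,\partial_w$. If $dz$ is the $V_\alpha$-component of $\omega$, we must show that $v\,\partial_wz$ is regular. We may assume that $v$ has a pole of order $\mu\geq1$ along $w=0$. All orders are taken for general $t$.

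Let $\mathcal M$ be the module generated by the $V_\alpha$-components of the $u_j$ over the germs of holomorphic functions of $(x,t)$. It consists of holomorphic forms. Since $\Phi\phi=\phi b$, it is stable under multiplication by $\lambda_\alpha$. Consider the operator
\[
\mathcal D\eta=\dot\eta+d(\lambda_\alpha\phi_\eta),\qquad\text{that is,}\qquad
\mathcal D(d\zeta)=d(\partial_t\zeta+v\,\partial_w\zeta).
\]
By \eqref{system}, $\mathcal D$ sends the generators into $\mathcal M$. For a germ $F(x,t)$ we have
\[
\mathcal D(F\eta)=F\,\mathcal D\eta+(\dot F+\lambda_\alpha\partial_xF)\eta .
\]
So $\mathcal D$ preserves $\mathcal M$.

For a non-zero form $\eta$, let $s(\eta)$ be its order in $w$ plus one. If $\eta$ is holomorphic and $s(\eta)\neq\mu+1$, then $s(\mathcal D\eta)=s(\eta)-\mu-1$. Iterating $\mathcal D$ on $\mathcal M$ never produces a pole. Hence $\mu+1$ divides $s(\eta)$ for every non-zero $\eta\in\mathcal M$.

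The $u_j$ generate $\cE$ generically, so $F\,dz\in\mathcal M$ for some non-zero germ $F(x,t)$. After multiplying $F$ by a power of $x-e$, its order in $w$ is divisible by $\mu+1$. Thus either $dz=0$ or $\mu+1$ divides $s(dz)$. In the second case $\partial_wz$ vanishes to order at least $\mu$. This proves the claim.
\end{proof}

\section{Totally geodesic subvarieties in the Prym loci}

\begin{proof}[Proof of Theorem \ref{C}]
Let $Y$ be the totally geodesic submanifold, and suppose that $H(V_\Q)$ is not constant. In particular $V_\Q$ is non-trivial. Choose a point of the base at which the period map of $H(W)$ is a submersion to $Y$ and the period map of $H(V_\Q)$ has non-zero differential.

We use the bounded realisation of the Siegel space centred at this point. Tangent vectors are then self-adjoint antilinear endomorphisms $\sigma$ of $H^{1,0}$. The submanifold $Y$ is the intersection of the domain with its tangent space, and this tangent space is a Jordan subtriple \cite[Ch.~II]{satake}. So it contains all odd powers of each of its elements. By the spectral theorem, it is spanned by elements with $\sigma^3=\sigma$.

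Every tangent vector of $Y$ comes from the base, so it preserves the $(1,0)$-part $E$ of $H(V_\Q)$. Some tangent vector is non-zero on $E$. We can therefore choose one with $\sigma^3=\sigma$ and $\sigma|_E\neq0$.

The linear disc in the direction $\sigma$ lies in $Y$. A neighbourhood of its centre lifts to the base. Along this lift $H(V_\Q)$ satisfies \eqref{geo}, and Theorem \ref{local} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Consider the towers $\tilde C\to C'\to\PP^1$ in which the first map is a double cover with $p$-dimensional Prym and the second has degree $k'\leq k$. They form finitely many algebraic families of constant topological type. In one of these, an irreducible component of the preimage of $Z$ dominates $Z$. We take a small ball around a general point of this component.

Put $d=2k'$. Let $W\subset\Q^d$ be the $(-1)$-eigenspace of the interchange of sheets of $\tilde C\to C'$. Then $H(W)$ is the Hodge structure of the Prym, and $\dim W=k'$. Decompose $W$ into irreducible representations. By Theorem \ref{C} and \eqref{dim}, the non-constant summands contribute at most $k(2k)^{c_0}$ to the dimension of the Prym, with $c_0$ absolute. This is at most $k^c$ for a suitable $c$.

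The other summands form a constant rational Hodge substructure over an open subset of the lift of $Z$ to the Siegel space. By analytic continuation, it is a constant Hodge substructure over the whole lift. It defines $A_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
By the Andr\'e--Oort theorem \cite{ts}, every irreducible component of the Zariski closure of a set of CM points is a Shimura subvariety. The statement passes from $\A_p$ to $\A_p^\delta$ by isogeny.

If the set in the corollary were infinite, it would be dense in some totally geodesic $Z$ of positive dimension. Theorem \ref{A} gives a common isogeny factor $A_0\neq0$. Some member of $Z$ is simple, so $\dim A_0=p$. Then all members of $Z$ are isogenous, and $Z$ is countable. This is absurd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Here $d=|G|$, and $W$ is induced from the sign character of $\langle\iota\rangle$. This representation is faithful, so each branch point is essential for some irreducible summand. Hence there is a summand $V_\Q$ with $n>|G|^{c-1}$.

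By \eqref{split}, $\cE$ is globally generated, so $E\to\cP_e$ is onto for every $e$. By \eqref{KS}, moving a single essential branch point gives $P\neq0$. Thus $H(V_\Q)$ is not constant. For $c$ large enough, Theorem \ref{C} shows that the family of Pryms is not totally geodesic.
\end{proof}

We end with two examples.

\medskip
\noindent\textbf{Example 1.} Let $F_1$, $F_2$ be coprime squarefree polynomials of even positive degree. Adjoining $\sqrt{F_1}$ gives an \'etale double cover of the hyperelliptic curve $y^2=F_1F_2$. Its Prym is the product of the Jacobians of $y^2=F_1$ and $y^2=F_2$ \cite{mumford}. Fix $F_1=x^{2s}-1$, and let $F_2$ run through the sextics. For every $s\geq2$ we obtain a Shimura threefold. So the factor $A_0$ in Theorem \ref{A} cannot be avoided, and the word ``simple'' cannot be dropped from Corollary \ref{B}.

\medskip
\noindent\textbf{Example 2.} If $W$ is irreducible, there is no room for such a constant factor. By Theorem \ref{C}, the locus of the $H(W)$ with more than $d^c$ essential branch points generically contains no totally geodesic subvariety of positive dimension. By Andr\'e--Oort, it then has only finitely many CM points, simple or not. This applies in the following cases:
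\begin{itemize}
\item Pryms of towers $\tilde C\to C'\to\PP^1$ of degree $2k$, $k\geq3$, whose monodromy contains the Weyl group of type $D_k$;
\item the Prym--Tyurin varieties of covers of degree $27$ with monodromy group the Weyl group of type $E_6$.
\end{itemize}

\end{document}
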